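\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\let\Im=\undefined
\let\Re=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[The critical angular regularity]{Wave propagation through slowly decaying potentials: the critical angular regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $d$-dimensional Schr\"odinger operator whose potential is $O(|x|^{-\gamma})$ and has tangential gradient $O(|x|^{-\beta})$. Nothing is assumed about the radial derivative. We find an explicit curve $\gamma=\gamma_c(\beta)$ above which the a.c. spectrum fills $\R^+$ and the WKB correction for real momenta is given by an evolution equation on the sphere. Below the curve, the a.c. spectrum can be empty if $d\ge4$, or if $d=3$ and $\gamma<3/4$.
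\end{abstract}\vspace{1cm}

This paper is about the absolutely continuous (a.c.) spectrum of
\[
H=-\Delta+V,\qquad x\in\R^d,\quad d\ge2,
\]
where $V$ is real, bounded, and decays slowly. Much of the work on this subject was driven by a problem of Simon \cite{simon}.

{\bf Conjecture.} If $\int V^2(x)(1+|x|)^{1-d}dx<\infty$, then $H$ has a.c. spectrum of infinite multiplicity on $\R^+$.

For spherically symmetric $V$ this follows from the theorem of Deift and Killip \cite{dk}. The a.c. spectrum is also known to survive for oscillating potentials \cite{den1,lns} and for sparse spherical barriers \cite{sparse}; see the survey \cite{survey}. Recently Becker and Yang \cite{by} disproved the conjecture in every dimension $d\ge2$. Their potential, which does not tend to zero, uses weak lenses to steer the waves into channels closed by barriers of fixed height.

We ask how close to spherical symmetry a decaying potential must be for the conclusion of the conjecture to hold. For $\gamma,\beta>0$, let $\cV(\gamma,\beta)$ be the class of real measurable $V$ with
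\[
|V(x)|\le C\langle x\rangle^{-\gamma},\qquad |V(x)-V(x')|\le C\langle x\rangle^{-\beta}|x-x'|\quad\text{whenever }|x|=|x'|.
\]
If $\gamma>1$, the potential is short-range and the a.c. spectrum is preserved \cite{yafaev}. If $\gamma<1/2$, it can be destroyed by a smooth spherically symmetric potential \cite{kls}. In between, the only result for these classes that we know of is the following.

\begin{theorem}[Perelman \cite{perelman}]
If $d=3$, $\gamma>1/2$ and $\beta>3/2$, then $\sigma_{ac}(H)=\R^+$.
\end{theorem}

For $\beta>3/2$ the WKB correction is a scalar factor, obtained by integrating $V$ along rays. For smaller $\beta$ this factor is no longer adequate. Denisov \cite{sparse} asked what the correction is for real momenta $k$, and proposed the solution of
\begin{equation}\label{parax}
2ik\,\partial_r u=(r^{-2}B+V)u,
\end{equation}
where $r=|x|$ and $B=-\Delta_\Sigma$ acts on the unit sphere $\Sigma$. He justified this proposal in \cite{evol} for potentials with short-range \emph{radial} derivatives. Potentials in $\cV(\gamma,\beta)$ can be rough in $r$, so they can reflect waves at a dense set of energies.

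Define the continuous function
\[
\gamma_c(\beta)=\begin{cases}
1,&\beta\le1,\\
2-\beta,&1\le\beta\le4/3,\\[2pt]
\dfrac{2(\beta-1)^2}{4\beta-5},&4/3\le\beta\le3/2,\\[6pt]
1/2,&\beta\ge3/2.
\end{cases}
\]
Our main result says that it is the threshold.

\begin{theorem}\label{main}
{\rm(a)} Let $d\ge2$ and $\gamma>\gamma_c(\beta)$. For every $V\in\cV(\gamma,\beta)$ we have $\sigma_{ac}(H)=\R^+$, with infinite multiplicity at a.e. positive energy.

{\rm(b)} Let $\gamma<\gamma_c(\beta)$. Assume that $d\ge4$, or that $d=3$ and $\gamma<3/4$. Then there is a smooth $V\in\cV(\gamma,\beta)$ for which $H$ has no a.c. spectrum.
\end{theorem}

Thus the threshold is determined for all $\beta$ if $d\ge4$, and for $\beta\ge5/4$ if $d=3$. Perelman's exponent $3/2$ can be lowered for every fixed $\gamma>1/2$, but not for all of them at once. Part (b) also shows that no pointwise bound with $\gamma<1$ is sufficient by itself when $d\ge4$.

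For $\beta>1$, part (a) follows from an asymptotic formula for the resolvent. We identify $L^2(\R^d)$ with $L^2(\R^+\times\Sigma)$ through multiplication by $r^{(d-1)/2}$, so that $H=-\partial_r^2+r^{-2}(B+c_d)+V$. Let $N$ be the least positive integer with $(2N+2)(\beta-1)>1$, and let $p_N$ be the Taylor polynomial of degree $N$ of $1-\sqrt{1-x}$. Define unitary operators $U(r,k)$ on $L^2(\Sigma)$ by
\begin{equation}\label{evol}
i\partial_rU=\Bigl(\Lambda+\frac V{2k}\Bigr)U,\qquad U(1,k)=I,\qquad \Lambda=k\,p_N\Bigl(\frac{B}{k^2r^2}\Bigr).
\end{equation}
For $\beta>5/4$ this is exactly \eqref{parax}. For $g\in L^2(\R^+\times\Sigma)$ and $\nu>0$, put
\[
\Psi^g_\nu(k)=\sqrt{\pi/2}\;k^{-1}\,1_{r>1}\,e^{ikr-\nu r/(2k)}\,U(r,k)g(k).
\]
We regard functions of $k>0$ as functions of $E=k^2$, equal to zero for $E<0$, and write
\[
\cR_\nu=(H-E-i\nu)^{-1},\qquad \|u\|_\nu^2=\frac\nu\pi\int_\R\|u(E)\|^2dE.
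\]

\begin{theorem}\label{wkb}
Let $d\ge2$, $\beta>1$, $\gamma>\gamma_c(\beta)$, and $V\in\cV(\gamma,\beta)$. There is an isometry $\Omega:L^2(\R^+\times\Sigma)\to L^2(\R^d)$ such that $H\Omega=\Omega k^2$ and
\begin{equation}\label{asymp}
\lim_{\nu\to0}\|\cR_\nu\Omega g-\Psi_\nu^g\|_\nu=0\quad\text{for every }g.
\end{equation}
\end{theorem}

\begin{proof}
Decreasing $\gamma$ and $\beta$, we may assume that $1/2<\gamma<1$, $1<\beta<3/2$, and $V\in\cV(\gamma,\beta_0)$ with $\beta_0>\beta$. This can be done without changing $N$ or violating $\gamma>\gamma_c(\beta)$. We are then in one of two cases:
\[
{\rm(I)}\quad\gamma+\beta>2,\qquad\qquad{\rm(II)}\quad\gamma+\beta\le2,\ \ \beta>4/3.
\]
In both, $\gamma+2\beta>3$. The letters $C,c$ denote positive constants that can change from line to line. Put
\[
L=r^{2-\beta},\qquad \eta=L/r,\qquad T=r\eta^2=r^{3-2\beta}.
\]
These are the angular momentum, the deflection angle, and the delay that a wave can acquire before it reaches the radius $r$. The idea is that a pulse of duration $T$ is reflected coherently only by pieces of the potential of length $T$. Its loss on $[R,2R]$ is therefore at most $TR^{1-2\gamma}$, which is small in case (I).

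We have $\|\cR_\nu f\|_\nu=\|f\|$ for $f\in L^2$, and $\|\Psi_\nu^g\|_\nu$ increases to $\|g\|$ as $\nu\to0$. So \eqref{asymp} determines $\Omega g$, forces $\|\Omega g\|=\|g\|$, and is preserved under limits in $g$. It is therefore enough to consider $k$ in a fixed compact interval $I\subset(0,\infty)$.

The statement is stable under two changes. First, if the potential in \eqref{evol} is changed by an element of $L^1(dr;L^\infty(\Sigma))$, then $U(r,k)$ becomes $U(r,k)(C(k)+o(1))$ with unitary $C(k)$. Second, if $H'-H$ is a compactly supported potential, the wave operator $\Omega_+(H,H')$ exists \cite{rs3}. By Plancherel's theorem, $\|\cR_\nu\Omega_+f-\cR_\nu'f\|_\nu\to0$ for $f$ in the a.c. subspace of $H'$.

So we may assume that $V=0$ for $r<R_*$, where $R_*$ is large depending on $I$. We may also replace $V$ in \eqref{evol} by $W(r,\cdot)=\Pi_{1/L}V(r,\cdot)$, where $\Pi_\rho$ is a smooth rotation invariant mollifier of radius $\rho$ on $\Sigma$. Indeed,
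\begin{equation}\label{W}
|V-W|\le Cr^{-1-c},\qquad |W|\le Cr^{-\gamma},\qquad |\nabla_\theta^lW|\le C_lL^l/r\quad(l\ge1).
\end{equation}
Finally, we take $g$ smooth and supported in the interior of $I\times\Sigma$. Define
\begin{gather*}
\psi=\sqrt{\pi/2}\,k^{-1}Ug,\qquad \Phi=\int_0^rW,\qquad S=kr-\frac{\Phi}{2k},\\
\Psi=e^{ikr}\psi=e^{iS}\varphi,\qquad P=e^{-iS}(H-k^2)e^{iS}.
\end{gather*}
Primes denote derivatives in $r$.

\begin{lemma}\label{model}
For $r\ge1$ and all $j,l$, we have in $L^2(\Sigma)$
\[
\|\nabla_\theta^l\psi\|\le CL^l,\qquad \|\partial_k^j\nabla_\theta^l\varphi\|\le CT^jL^l,\qquad\|\partial_k^j\varphi'\|\le C\eta^2T^j.
\]
Moreover,
\begin{equation}\label{error}
P\varphi=\frac i{2k}(W\varphi)'+G,\qquad\|\partial_k^jG\|\le CT^jr^{-1-c}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ run over the infinitesimal rotations, which commute with $B=-\sum X^2$. Put $\|f\|_{l,r}=\sum_{|\alpha|\le l}L(r)^{-|\alpha|}\|X^\alpha f\|$. If $f$ solves the evolution equation, then $X^\alpha f$ solves it with a source made of terms $(X^{\alpha_1}W)(X^{\alpha_2}f)$, $\alpha_1\ne0$. Unitarity, \eqref{W}, and induction in $l$ give $\|f(r)\|_{l,r}\le C\|f(r_1)\|_{l,r_1}$ for $r\ge r_1$.

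Since $|\nabla_\theta^l\Phi|\le CL^l$ for $l\ge1$, multiplication by $e^{\pm i\Phi/2k}$ is bounded in these norms. Hence the same estimate holds for the equation $i\varphi'=\tilde\Lambda\varphi$, where $\tilde\Lambda$ is obtained from $\Lambda$ by replacing each $X$ with $X-i(X\Phi)/2k$. Every $\partial_k^j\tilde\Lambda$ has norm $O(\eta^2)$ from $\|\cdot\|_{l+2N,r}$ to $\|\cdot\|_{l,r}$. Differentiate the equation in $k$ and use Duhamel's formula together with $\int^r\eta^2T^{j-1}\le CT^j$. This gives the first set of bounds.

A direct computation gives \eqref{error} with
\[
G=\frac{W^2\varphi}{4k^2}+e^{i\Phi/2k}\Bigl[i\Lambda'+\frac{\Lambda W}{2k}+V-W+\frac{c_d}{r^2}+\Bigl(\frac B{r^2}-2k\Lambda+\Lambda^2\Bigr)\Bigr]\psi.
\]
Since $x-2p_N+p_N^2$ is divisible by $x^{N+1}$, the terms have sizes $r^{-2\gamma}$, $\eta^2/r$, $\eta^2r^{-\gamma}$, $r^{-1-c}$ and $\eta^{2N+2}$. All of them are $O(r^{-1-c})$, and each derivative in $k$ costs at most $T$.
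\end{proof}

The term $(W\varphi)'$ is the source of the reflected wave, and it is not integrable. The next lemma controls it for the true operator $H$. As in \cite{den1,perelman}, we pass to complex $k$, but we stay within $1/T$ of the real line and use only an energy estimate of Agmon type. In the next two lemmas $R$ is large, and $T,L,\eta$ stand for their values at $r=R$ unless an argument is shown. Put
\[
\tn G^2=\sum_{j\le2}T^{-2j}\int_I\|\partial_k^jG\|_{L^2(\R^+\times\Sigma)}^2dk.
\]

\begin{lemma}\label{smooth}
Let $G_0,G_1$ be supported in $R\le r\le4R$ and, as functions of $k$, be $C^2$ and supported inside $I$. Then for all $\nu>0$
\[
\|\cR_\nu e^{iS}(G_1'+G_0)\|_\nu^2\le C\bigl(T\tn{G_1}^2+R\tn{G_0}^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $k=\tau+i\epsilon$ with $\tau\in I$ and $0<\epsilon\le1/T$. Let $\tilde\eta(r)$ equal $\eta(r)$ on $[R_*,R]$ and be constant on each side of this interval. Choose $h(r)$ with $h(0)=0$ and $h'=C_1\epsilon\tilde\eta^2$, and put $\tilde S=S-ih$. In Cartesian coordinates, the quadratic form of $e^{-i\tilde S}(H-k^2-i\nu)e^{i\tilde S}$ is
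\[
\mathfrak a[\phi]=\int|\nabla\phi|^2+2\nabla\tilde S\cdot\Im(\bar\phi\nabla\phi)+\bigl((\nabla\tilde S)^2+V-k^2-i\nu\bigr)|\phi|^2.
\]
Here $\nabla\tilde S=(k-ih')x/r-\nabla\Phi/2k$, so
\[
(\nabla\tilde S)^2+V-k^2=-2ikh'-h'^2+\frac{ih'W}k+V-W+\frac{|\nabla\Phi|^2}{4k^2}.
\]
Also $|\nabla\Phi|^2+|V-W|\le C\tilde\eta^2$. Divide by $k$ and take the imaginary part. The term with $\nu$ has the favorable sign, and we get
\begin{align*}
-\Im\frac{\mathfrak a[\phi]}k\ge\int&\frac{\epsilon}{|k|^2}|\nabla\phi|^2-C(h'+\epsilon\tilde\eta)|\phi||\nabla\phi|\\
&+\bigl(2h'-C\epsilon\tilde\eta^2-Ch'(h'+|W|)\bigr)|\phi|^2.
\end{align*}
If we choose first $C_1$ and then $R_*$ large, this is at least $c\epsilon(\|\nabla\phi\|^2+\|\tilde\eta\phi\|^2)$.

By the Lax--Milgram lemma, the conjugated equation has a solution $\phi\in H^1$ for every right-hand side $F\in H^{-1}$. Since $e^{i\tilde S}$ is bounded and Lipschitz, $e^{i\tilde S}\phi=(H-k^2-i\nu)^{-1}e^{i\tilde S}F$. For $F=G_1'+G_0$, put $[F]=\|G_1\|+\eta^{-1}\|G_0\|$. On $[R,4R]$ we have $|h-h(R)|\le C\epsilon T\le C$ and $h'\le C\eta$. Hence the analytic function $M(k)=e^{-iS}(H-k^2-i\nu)^{-1}e^{iS}$ obeys, for two such sources,
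\begin{equation}\label{M}
|\langle M(k)F_1,F_2\rangle|\le C\epsilon^{-1}[F_1][F_2].
\end{equation}

Now extend $F=G_1'+G_0$ to complex $k$ by $\tilde F(\tau+i\epsilon)=F(\tau)+i\epsilon\partial_\tau F(\tau)$. Take a smooth $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and let
\[
f(k)=2k\,\chi(T\epsilon)\langle M(k)\tilde F(k),\tilde F(\bar k)\rangle.
\]
Since $(\partial_\tau+i\partial_\epsilon)\tilde F=i\epsilon\partial_\tau^2F$, estimate \eqref{M} gives
\[
|(\partial_\tau+i\partial_\epsilon)f|\le CT^2\sum_{j\le2}T^{-2j}[\partial_\tau^jF]^2.
\]
The left side of the lemma equals $\pi^{-1}\Im\int_If(\tau)d\tau$. Apply Green's formula in the strip $0<\epsilon<1/T$ and use $T\eta^{-2}=R$.
\end{proof}

Fix a smooth partition of unity $\{\chi_R\}$, $R=2^n$, with $\chi_R$ supported in $[R,4R]$. Put $w=e^{-\nu r/(2k)}$.

\begin{lemma}\label{key}
$\|\cR_\nu\,w\chi_R(H-k^2)\Psi\|_\nu\le CR^{-c}$, uniformly in $\nu>0$.
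\end{lemma}

\begin{proof}
The function $\chi=w\chi_R$ satisfies $|\partial_r^l\partial_k^j\chi|\le CR^{-l}(1+\nu R)^{-1}$. In case (I), Lemmas \ref{model} and \ref{smooth} bound the square of the left side by $C(TR^{1-2\gamma}+R^{-c})$, and $TR^{1-2\gamma}=R^{2(2-\gamma-\beta)}$.

Consider case (II). Then $N=1$. We will correct $\Psi$ on each ray by a transformation of the kind used in the one-dimensional theory \cite{ck}. The new point is to show that the wave cannot concentrate on the rays that are resonant for its own momentum.

Call a quantity \emph{small} if it is $O(R^{-c})$. Put $v=R^{-\gamma}$, $\epsilon=1/T$, and $\kappa=(3-2\beta)/(\beta-1)<1$. The four numbers
\begin{equation}\label{small}
Rv^2,\qquad R\eta^3,\qquad vT^2,\qquad Rv^2(\eta/v)^{\kappa}
\end{equation}
are small. For the last one this is exactly the condition $\gamma>\gamma_c(\beta)$. For the third, note that $\gamma_c-(6-4\beta)=2(3\beta-4)^2/(4\beta-5)\ge0$. We fix $\delta>0$ much smaller than the exponents in \eqref{small}.

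We first estimate how much the wave can concentrate. For $\eta R^{2\delta}\le\rho\le1$, put
\begin{gather*}
m_\rho(\theta,\theta')=\rho^{1-d}(1+|\theta-\theta'|^2/\rho^2)^{-d},\\
\mathfrak m_\rho(\theta')=\sup_{k\in I,\ R\le r\le4R}\int m_\rho(\theta,\theta')|\varphi(r,k,\theta)|^2d\theta.
\end{gather*}
We claim that
\begin{equation}\label{conc}
\int_\Sigma\mathfrak m_\rho\le C(R^{2\delta}/\rho)^\kappa.
\end{equation}
Define $R'\in[1,R]$ by $\eta(R')=\rho R^{-2\delta}$. For $r\ge R'$, the number $\lambda=L(r)R^\delta$ exceeds $1/\rho$. Interpolation on balls of radius $\rho$ and Lemma \ref{model} give, for large $l$,
\begin{align*}
\int m_\rho|\nabla_\theta\psi|^2&\le C\lambda^2\int m_\rho|\psi|^2+C\lambda^{2-2l}\int m_\rho|\nabla^l_\theta\psi|^2\\
&\le C\lambda^2Y,\qquad\text{where }Y(r)=1+\int m_\rho|\psi|^2.
\end{align*}
Since $|\nabla_\theta m_\rho|\le Cm_\rho/\rho$, the evolution equation yields $Y'\le C\lambda\rho^{-1}r^{-2}Y$. The coefficient has integral at most $CR^{\delta}\eta(R')/\rho\le C$ over $[R',\infty)$. So $Y(r)\le CY(R')$. As $|\psi|=|\varphi|$, we obtain
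\begin{align*}
\int\mathfrak m_\rho&\le C+C\int\sup_k|\varphi(R',k,\theta)|^2d\theta\\
&\le C+C\int_I\|\varphi(R')\|\,\|\partial_k\varphi(R')\|\,dk\le CT(R').
\end{align*}
This is \eqref{conc}.

Next, for a real compactly supported function $f(r)$ define
\begin{gather*}
Q[f](r,k)=\frac1{2ik}\int_0^\infty e^{(2ik-\epsilon)s}f(r+s)ds,\\
\cQ[f](k)=\int|\hat f(\xi)|^2\mu(2k+\xi)d\xi,\qquad\mu(\xi)=1+(\xi^2+\epsilon^2)^{-1/2}.
\end{gather*}
Then $\cQ[f]\le CT\|f\|^2$, $\int_I\cQ[f]dk\le C\|f\|^2\log R$, and
\begin{equation}\label{Qbounds}
\epsilon\int|Q[f]|^2dr\le C\cQ[f],\qquad\sup_r\Bigl|\int_{-\infty}^rfQ[f]\Bigr|\le C\cQ[f]\log R.
\end{equation}
To see the last bound, estimate the integral by $C(\cQ[f]\,\cQ[f1_{(-\infty,r)}])^{1/2}$. The weight $\mu$ has $A_2$ constant $O(\log R)$, and the norm of the Hilbert transform on $L^2(\mu)$ is at most a multiple of this constant \cite{pet}. Both bounds in \eqref{Qbounds} persist if $k$ on the left is replaced by a complex number within $\epsilon/4$ of it.

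Let $W^\flat=W1_{[R,4R]}$ and $\rho_j=2^j\eta R^{2\delta}$. Let $J$ be the first index with $\rho_J\ge v/\eta$. Write $W^\flat=W_*+\sum_{j=0}^JW_j$, where
\[
W_*=W^\flat-\Pi_{\rho_0}W^\flat,\qquad W_j=(\Pi_{\rho_j}-\Pi_{\rho_{j+1}})W^\flat\ \ (j<J),\qquad W_J=\Pi_{\rho_J}W^\flat.
\]
Since $|\nabla_\theta W^\flat|\le C\eta$, we have $|W_*|\le C\eta\rho_0$ and $\rho_j^{|\alpha|}|X^\alpha W_j|\le C\eta\rho_j$. In particular, $\cQ[W_*]\le CR^{4\delta}(R\eta^3)^2\le R^{-\delta}$. Put
\[
\cQ^*(k,\theta)=\sum_{j=0}^J\sum_{|\alpha|\le d}\rho_j^{2|\alpha|}\int m_{\rho_j}(\theta,\theta')\,\cQ[X^\alpha W_j(\cdot,\theta')](k)\,d\theta'.
\]
Sobolev's inequality on balls of radius $\rho_j$ gives $\cQ[W^\flat]\le C\cQ^*\log R+CR^{-\delta}$. Let $Q=Q[W^\flat]$, and apply the same inequality to each $Q[W_j]$ at fixed $r,k$. With \eqref{conc} and \eqref{Qbounds} we get
\begin{equation}\label{avg}
\begin{split}
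\int_I\int_R^{4R}\!\!\int_\Sigma\Bigl(\frac{\cQ^*}R+\epsilon|Q|^2\Bigr)|\varphi|^2
&\le C\log^2R\sum_jR(\eta\rho_j)^2\Bigl(\frac{R^{2\delta}}{\rho_j}\Bigr)^\kappa+CR^{4\delta}(R\eta^3)^2\\
&\le R^{-2\delta}.
\end{split}
\end{equation}
Here the sum is dominated by its last term, and we used \eqref{small}.

Now we correct the wave. Let $\omega=\omega_0(R^\delta\cQ^*)$, where $\omega_0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Then $|\partial_k^j\nabla_\theta^l\omega|\le CT^j\rho_0^{-l}$. Put
\[
a=\exp\Bigl(\frac1{2ik}\int_0^rW^\flat Q\Bigr),\qquad y=a(1+Q),\qquad b=\omega y,\qquad z=(1-b)\varphi.
\]
Always $|Q|\le CvT$. On the support of $\omega$, the function $a-1$ is small by \eqref{Qbounds}, also on complex discs of radius $\epsilon/4$ in $k$. So \eqref{avg} shows that $R^{-1}\int_I\int_R^{4R}\|z\|^2$ is small.

By Cauchy's estimates, for each function $F$ appearing below, $T^{-j}\partial_k^jF$ is bounded in $L^2$ by $C_jR^C$ with $C$ independent of $j$. By interpolation in $k$, it is therefore enough to check smallness of $L^2$ norms when we apply Lemma \ref{smooth}.

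We have $P=P_1+r^{-2}\tilde B+V-W+c_dr^{-2}$, where $\tilde B=e^{-iS}Be^{iS}$ and
\[
P_1\phi=-\Bigl(\phi'+2ik\phi-\frac i{2k}W\phi\Bigr)'+\frac i{2k}W\phi'+\frac{W^2}{4k^2}\phi.
\]
On $[R,4R]$ we have $Q'+2ikQ=\frac i{2k}W+\epsilon Q$ and $2ika'=WQa$. Hence, on the support of $\omega$,
\[
P_1y=-\bigl(\epsilon aQ+a'(2+Q)\bigr)'+O(v^2).
\]
By the product rule and \eqref{error},
\[
P(b\varphi)=(P_1b)\varphi-2b'\varphi'+b\Bigl(\frac i{2k}W\varphi'+G-\frac{W^2}{4k^2}\varphi\Bigr)+r^{-2}[\tilde B,b]\varphi.
\]
Here $|b'|\le CvT$. By \eqref{W}, $|\nabla_\theta^ly|\le CvTL^l$ for $l=1,2$ on the support of $\omega$. Therefore $|\nabla_\theta^lb|\le C(vT+R^{-2\delta}/T)L^l$. Using Lemma \ref{model}, we find $P(b\varphi)=G_1'+G_0$ with
\[
|G_1|\le C(\epsilon|Q|+v^2T)|\varphi|,\qquad R\|G_0(r)\|\le C(vT^2+Rv^2+R^{-2\delta}+R^{-c}).
\]
By \eqref{small} and \eqref{avg}, both $T\|G_1\|^2$ and $R\|G_0\|^2$ are small.

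Finally,
\[
\chi P\varphi=\chi P(b\varphi)+P(\chi z)+2(\chi'z)'-\chi''z+2iS'\chi'z.
\]
Lemma \ref{smooth} shows that all terms except the second give a small contribution. For the second,
\[
\|\cR_\nu(H-k^2)e^{iS}\chi z\|_\nu^2\le4\|\chi z\|_\nu^2\le\frac CR\int_I\int_R^{4R}\|z\|^2,
\]
which is small too.
\end{proof}

We can now finish the proof of the theorem. Let $\zeta_R=\sum_{R'\ge R}\chi_{R'}$ and $f_R=[H,\zeta_R]\Psi$. Then
\[
(H-k^2-i\nu)w\zeta_R\Psi=wf_R+\sum_{R'\ge R}w\chi_{R'}(H-k^2)\Psi-w''\zeta_R\Psi-2w'e^{ikr}(\zeta_R\psi)'.
\]
Since $\|\psi'(r)\|\to0$, the last two terms have $L^2$ norm $o(\nu^{1/2})$ as $\nu\to0$. The same is true of $(w-1)f_R$. As $\|\cR_\nu\|\le1/\nu$, Lemma \ref{key} gives
\[
\limsup_{\nu\to0}\|\Psi_\nu^g-\cR_\nu f_R\|_\nu\le CR^{-c}.
\]
The source $f_R(E)$ is smooth and compactly supported in $E$, so $f_R(E)=\int e^{itE}F_R(t)dt$ with $F_R$ rapidly decaying. Put $\Omega_Rg=\int e^{itH}F_R(t)dt$. The spectral theorem gives
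\[
\|\cR_\nu(e^{itE}-e^{itH})F\|_\nu^2=2(1-e^{-\nu|t|})\|F\|^2.
\]
Hence $\|\cR_\nu f_R-\cR_\nu\Omega_Rg\|_\nu\to0$. It follows that $\|\Omega_Rg-\Omega_{2R}g\|\le CR^{-c}$, and that $\Omega g=\lim\Omega_Rg$ satisfies \eqref{asymp}. Integration by parts in $t$ gives $H\Omega_Rg=\Omega_R(k^2g)$, and this identity passes to the limit.
\end{proof}

Theorem \ref{main}(a) follows: $H$ contains a copy of multiplication by $k^2$ on $L^2(\R^+\times\Sigma)$, and its negative spectrum is discrete. For $\beta\le1$ the potential is short-range.

We turn to the counterexamples. The plan is to build, far from the origin, a weak potential that sends almost every outgoing wave back to its source. This plan, and the use of an adiabatic lens and of compactly supported approximate solutions, are shared with \cite{by}. The difference is that our reflectors must decay, so each of them works only in a narrow band of momenta. We therefore first sort the waves by momentum into disjoint beams. This is done over many scales, at the maximal rate that the delay $T$ allows.

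\begin{proof}[Proof of Theorem \ref{main}{\rm(b)}]
For $\beta\ge3/2$ we use the spherically symmetric examples mentioned above, so let $\beta<3/2$. Put $n=d-2$. We claim that there are numbers $t,s,h$ with
\begin{gather}
0<t<1,\qquad\frac{1-t}2<s<\frac12,\qquad t\le ns,\qquad0<h\le1,\label{e1}\\
\gamma<2s,\qquad\beta<\frac{3-t}2,\qquad\gamma<\frac{1+ht}2,\qquad\beta<\frac{3+ht}2-hs.\label{e2}
\end{gather}
Choose $\beta'\in(\max(\beta,1),3/2)$ with $\gamma<\gamma_c(\beta')$, and with $\beta'>5/4$ if $d=3$. Put $t=3-2\beta'$. If $t\le1/3$, take $s=(1-t)/2$ and $h=t/(1-2t)$. Otherwise take $s=\min(t,1/2)$ and $h=1$. Then $(1+ht)/2=\gamma_c(\beta')$, and \eqref{e2} holds with non-strict inequalities for the pair $(\gamma_c(\beta'),\beta')$. So it holds strictly for $(\gamma,\beta)$. A slight change of $s$ gives \eqref{e1}.

Fix a compact interval $I\subset(0,\infty)$. The first two lemmas provide the two ends of the construction. The reflector is a finite potential of Pearson's type \cite{pearson}.

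\begin{lemma}\label{reflector}
Let $J\subset I$ be an interval of length $1/\ell$, where $R^c\le\ell\le R^{1-c}$, and let $\delta>0$. For large $R$ there is $V_J\in C_0^\infty(R,3R/2)$ with $|V_J|\le(R\ell)^{-1/2}\log R$ and the following property. For all $k\in J$ outside a set of measure $\delta|J|$, the equation $-Y''+V_JY=k^2Y$ has a real solution such that
\begin{gather*}
Y=\cos(kr+\alpha(k))\ \ (r<R),\qquad |Y|+|Y'|\le1/R\ \ (r>3R/2),\\
\int_R^{2R}Y^2\le CR/\delta.
\end{gather*}
\end{lemma}

\begin{proof}
Put $a=(R\ell)^{-1/2}\log R$, so that $a\ell\to0$. Consider the bump $a\chi(r/\ell)\cos(2k_Jr)$, where $k_J$ is the center of $J$ and $\chi\in C_0^\infty(0,1)$ is nonzero with $0\le\chi\le1$. Write a real solution as $\Re(Ze^{ikr})$ where the potential vanishes. Crossing the bump translated by $b$ replaces $Z$ with $\mathsf aZ+\mathsf be^{-2ikb}\bar Z$, where $|\mathsf a|^2-|\mathsf b|^2=1$. The first Born approximation gives $|\mathsf b|\asymp a\ell$ for all $k\in J$.

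Place $\lfloor R/5\ell\rfloor$ bumps at $b_j=R+(2j+\xi_j)\ell$, where the $\xi_j$ are independent and have a fixed density in $C_0^\infty(0,1)$. Modulo $2\pi$, the phase $2kb_j$ is uniform up to $O(\ell^{-\infty})$. So the increments of $\log|Z|$ are $O(a\ell)$, and their conditional mean is $\log|\mathsf a|+O(\ell^{-\infty})\asymp(a\ell)^2$. By Chebyshev's inequality, $\log|Z|$ grows by at least $c\log^2R$ with probability $1-o(1)$. Hence, for some realization, the transmission coefficient is at most $e^{-c\log^2R}$ on all but a fraction $\delta/2$ of $J$.

Let $Y_+$ be the scattering solution incident from the left. Let $\mathsf E$ be the spectral projection of $-\partial_r^2+V_J$ on $\{k^2:k\in J\}$. We have $|V_J|\le|J|$, so at the point $k_J^2+2i|J|$ the resolvent is the free resolvent times an operator of norm at most $2$. This gives
\[
\int_J\int_R^{2R}|Y_+|^2\le2\pi\|1_{[R,2R]}\mathsf E\|_{HS}^2\le CR|J|.
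\]
Discard another fraction $\delta/2$ of $J$, and let $Y$ be the real part of a suitable multiple of $Y_+$. The multiplier can be taken of modulus at most $1$.
\end{proof}

\begin{lemma}\label{capture}
Let $\phi\ge0$ be smooth with $\|\phi\|_2=1$, and let $\xi\in\R^n$. Assume that $\phi(\cdot-u\xi)$ is supported in $(-1/2,1/2)^n$ for $0\le u\le\max_Ik^{-2}$. For every $\epsilon'>0$ there is a real $W\in C_0^\infty((-\infty,0)\times\mathbb T^n)$ with the following property. For each $k\in I$, the solution of $2ik\partial_\tau\psi=(-\Delta_Z+W)\psi$ that equals $1$ for $\tau\ll0$ satisfies
\[
\|\psi(0)-e^{i\alpha(k)}\phi(\cdot-k^{-2}\xi)\|_2<\epsilon'
\]
for some real $\alpha(k)$.
\end{lemma}

\begin{proof}
For $0\le u<1$, the positive function $\phi_u=(1-u+u\phi^2)^{1/2}$ is the normalized ground state of $\mathcal H_u=-\Delta+\Delta\phi_u/\phi_u$, with eigenvalue $0$. Raise $u$ smoothly from $0$ to a value close to $1$ during a long time $\tau_0$. As in the adiabatic theorem \cite{kato}, the function $\phi_u+2ik\mathcal H_u^{-1}\partial_\tau\phi_u$ solves the equation up to $O(\tau_0^{-2})$. After we switch the potential off quickly, $\psi$ is close to $\phi$ for all $k\in I$.

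Next let $X(\tau)$ move along the segment from $0$ to $\xi$ in a short time $\tau_1$. Take $W=-2\ddot X\cdot Z$ on a neighborhood of the supports in the statement. With a suitable real $\alpha(\tau,k)$, the function $e^{i\dot X\cdot Z/k+i\alpha}\phi(Z-k^{-2}X)$ solves the equation up to a term of norm $\|\Delta\phi\|$. The accumulated error is $O(\tau_1)$.
\end{proof}

We now describe the geometry. Given $\delta,\epsilon>0$, we will choose, in this order, a small $\epsilon'$ and large numbers $K_0,N_0,R_0$. Put $\theta_0=R_0^{-1/4}$. Use the coordinates $\theta=(\hat z\cos y,\sin y)$ on $\Sigma$, where $\hat z\in S^n$ is the point with normal coordinates $z\in\R^n$. On the patch $|y|,|z_i|<\theta_0$ the metric is $dy^2+g_{ij}dz_idz_j$ with $g_{ij}=\delta_{ij}+O(\theta_0^2)$.

For large $R_0$, disjoint rotated copies of this patch cover all of $\Sigma$ except a set of arbitrarily small measure. Choose cutoffs $\chi,\tilde\chi$ supported in these patches and smooth on the scale $\theta_0$, with $\tilde\chi=1$ on the support of $\chi$ and $\|1-\chi\|_2\le\epsilon'$. We place the same potential in each patch and always multiply it by $\tilde\chi$. All waves carry the factor $\cA=\chi A$, where $A$ is real and $\|A\|_{C^2(\Sigma)}\le1$.

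Cut the range of $k^{-2}$, $k\in I$, into $N_0$ equal intervals, and halve these repeatedly. The corresponding sets $J\subset I$ after $j$ halvings are the \emph{windows} of generation $j$. On $J$, let $\lambda\in[-1/2,1/2]$ be the increasing affine function of $k^{-2}$, and let $k_J$ correspond to $\lambda=0$. With $\omega_j=2^{-j}/N_0$, we have
\[
k-k_J=-c_J\omega_j\lambda(1+O(\omega_j)),\qquad c_J\asymp1.
\]
Put
\[
K_j=K_0+j,\qquad R_j=2^{j/t}R_0,\qquad D_j=D_*R_0^{-1/2}2^{-js/t},\qquad\sigma_j=D_jK_j^{-3}.
\]
Since $s<1/2$, we can choose $D_*\le CK_0^{10}$ so that $R_jD_j^2\ge K_j^{20}$ for all $j\ge0$. Call $k$ \emph{good} if $|\lambda|\le1/2-K_j^{-2}$ in every generation $j$. The remaining $k$ have measure $O(1/K_0)$.

Let $e_j$, $j\in\mathbb Z$, run periodically through the coordinate vectors of $\R^n$. To a window $J$ of generation $j$ we attach a box $Q_J$ with center $z_J$ and side $D_l$ in the direction $e_l$, $j-n<l\le j$. The boxes of generation $0$ form a row, placed so that $z_J+\lambda D_0e_0=k^{-2}\xi$ for a fixed vector $\xi$. The two halves of $J$ get the centers $z_J\pm\frac12D_{j+1}e_{j+1}$. Since $t\le ns$, their boxes are disjoint and lie in $Q_J$.

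Everything is extended periodically in $z$, with period $P=C_IN_0D_0$ so large that one period cube contains all the boxes and the origin well inside. Fix a nonzero smooth $\phi\ge0$ supported in the unit ball. The \emph{beam} of generation $j$ is
\[
a_j(z,k)={\rm const}\cdot\phi\bigl((z-z_J-\lambda D_je_j)/\sigma_j\bigr),\qquad k\in J,
\]
periodized and normalized to have mean square $1$.

\begin{lemma}\label{stage}
Let $K_0$, then $N_0$, then $R_0$ be large, and let $j=O(\log R_0)$. Write $R=R_j$, $K=K_j$, $\omega=\omega_j$. There is a smooth potential $V$, supported in $R_j<r<R_{j+1}$, with
\begin{equation}\label{Vstage}
|V|\le CK^CR^{-2s},\qquad|\nabla_\theta V|+|r\partial_rV|\le CK^CR^{-(1-t)/2},
\end{equation}
and with the following property. For each good $k$ there is a function $\Psi$, equal to $\cA a_je^{ikr}$ near $R_j$ and to $\cA a_{j+1}e^{ikr+i\alpha_j(k)}$ near $R_{j+1}$, such that $\|\Psi(r)\|\le C$ and
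\begin{equation}\label{estage}
R\|(-\Delta+V-k^2)\Psi(r)\|\le CK^{-2}+CK^C\omega\,2^{j(1-2s)/t}+R_0^{-c}.
\end{equation}
The constants $C$ do not depend on $K_0,N_0,R_0$. The real phase $\alpha_j(k)$ is the same in all patches and periods, and does not depend on $A$.
\end{lemma}

\begin{proof}
We work with one window $J$. Put $Z=z-z_J$ and $m_0=K^{10}R^{-1/2}/D_j\le1$. Divide $[R_j,R_{j+1}]$ into five equal parts and perform five moves:
\begin{enumerate}
\item contract the beam about $z_J$ by the factor $m_0$;
\item translate its center to $z_J$;
\item dilate it by the factor $\sigma_{j+1}/\sigma_j$;
\item translate its center to $z_J+2m_0\lambda D_{j+1}e_{j+1}$;
\item expand it about $z_J$ by the factor $1/m_0$.
\end{enumerate}
The result is $a_{j+1}$. The \emph{current box} is $Q_J$, scaled about $z_J$ along with the beam in moves (1) and (5). Let $w$ be its shortest side, so that $K^{10}R^{-1/2}\le w\le D_j$. For good $k$, the beam stays in the concentric box that is smaller by the factor $1-K^{-2}$. We cut every potential off between these two boxes. Then different windows do not interact.

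Call an error \emph{negligible} if its $L^2(\Sigma)$ norm is $O(R_0^{-c}/R)$. All amplitudes $a(r,z)$ and phases $S(r,z)$ below satisfy
\[
\|\partial_r^l\nabla_z^ia\|\le K^CR^{-l}w^{-i},\qquad|\partial_r^l\nabla_z^iS|\le K^CR^{1-l}w^{2-i}\qquad(l+i\le2).
\]
Both $\theta_0$ and $w/\theta_0$ are $O(R_0^{-1/4})$, and $K=O(\log R_0)$. So for $\Psi_0=\cA ae^{ik(r+S)}$ we have, up to negligible errors,
\begin{equation}\label{go}
\begin{split}
(-\Delta-k^2)\Psi_0=\cA e^{ik(r+S)}\Bigl[&k^2\Bigl(2S'+S'^2+\frac{|\nabla_\theta S|^2}{r^2}\Bigr)a\\
&-2ik\Bigl(a'+\frac{\nabla_zS\cdot\nabla_za}{r^2}+\frac{a\Delta_zS}{2r^2}\Bigr)-\frac{\Delta_za}{r^2}\Bigr].
\end{split}
\end{equation}
The width of the beam is always at least $cK^7R^{-1/2}$, so the last term is $O(K^{-14}/R)$. We choose $S$ so that the middle term vanishes.

For a dilation with factor $m(r)$, take $a=m^{-n/2}a_{\rm in}(Z/m)$ and $S=r^2m'|Z|^2/(2m)$, where $a_{\rm in}$ is the incoming beam. We can arrange $|(\log m)^{(l)}|\le CKR^{-l}$ for $l\ge1$, since $\log(1/m_0)\le CK$. Take
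\[
V=-k_J^2\bigl(2S'+S'^2+r^{-2}|\nabla_\theta S|^2\bigr).
\]
Then $|V|+|rV'|\le K^Cw^2$ and $|\nabla_\theta V|\le K^Cw$. This gives \eqref{Vstage}, because $w\le D_*R^{-s}$ and $s>(1-t)/2$. The first term in \eqref{go} is cancelled up to $O(\omega K^CD_j^2)$, which is allowed in \eqref{estage}.

In a translation, $w=K^{10}R^{-1/2}$ and the center moves as $z_J+\lambda X(r)$ with $|X^{(l)}|\le CwR^{-l}$. Take $S=\lambda r^2X'\cdot Z+S_0(r,k)$. Let $\chi_1(r)$ be a cutoff supported in the interval of the move and equal to $1$ on the support of $X'$. Put
\[
F=\chi_1^2\bigl(K^{21}/R-2k_J^2(r^2X')'\cdot Z\bigr).
\]
For large $K_0$ the bracket is $\asymp K^{21}/R$ on the current box. Define $S_0$, starting from zero, by
\[
k^2(2S_0'+\lambda^2r^2|X'|^2)+\lambda\chi_1^2K^{21}/R=0.
\]
Then \eqref{go} shows that $(-\Delta+\lambda F-k^2)\Psi_0$ obeys \eqref{estage}.

The potential $\lambda F$ depends on $k$. We imitate it by the second order effect of a nearly resonant grating in the variable $y$; in physics this effect is known as the light shift. Let $q$ be a large constant and put
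\[
\rho=K^q/R,\qquad\eta^2=\rho K^{-24}/\omega,\qquad M=R\eta,\qquad\Theta=My+\vartheta(r),
\]
where $\vartheta'=(k_J^2-M^2/r^2+\rho)^{1/2}-k_J$. For large $N_0$ and $R_0$ we have $\rho\ll\eta^2$, and $\eta^2\le K^q\min(R^{t-1},N_0/R_0)$. Thus $\vartheta'\asymp-\eta^2$. The numbers $d_l=(k+l\vartheta')^2+l^2M^2/r^2-k^2$ satisfy
\[
d_1=\rho+2(k-k_J)\vartheta'=\rho\bigl(1+\lambda\kappa(1+O(\omega))\bigr),\qquad\kappa(r):=-2c_J\omega\vartheta'/\rho\asymp K^{-24}.
\]
Also $d_l=ld_1+(l^2-l)(\vartheta'^2+M^2/r^2)$, so $d_{-1},d_2\asymp\eta^2$. Put $b=(\rho F/\kappa)^{1/2}$ and
\[
V=2b\cos\Theta+\frac{b^2}\rho,\qquad
\Psi=\Psi_0\Bigl(1-\frac{b}{d_1}e^{i\Theta}-\frac b{d_{-1}}e^{-i\Theta}+\frac{b^2}{d_1d_2}e^{2i\Theta}\Bigr).
\]
Since $|V|\le K^C/R$, this potential obeys \eqref{Vstage}. Note that $b^2/\rho\le CK^{45}/R$ and $b/\rho\le CK^{(45-q)/2}$.

We have $|\nabla_\theta y|=1$ and $\nabla_\theta y\cdot\nabla_\theta z_i=0$ exactly, and $\eta/\theta_0\le R_0^{-c}$. Hence $-\Delta-k^2$ acts on the correction containing $e^{il\Theta}$ as multiplication by $d_l$. The error in this statement, and the product of $b^2/\rho$ with the corrections, are $O(K^{C-q/2}/R)$ with $C$ independent of $q$. We fix $q$ so that this is $O(K^{-2}/R)$.

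The terms $be^{\pm i\Theta}\Psi_0$ and $b^2d_1^{-1}e^{2i\Theta}\Psi_0$ now cancel. The terms containing $b^2/d_{-1}$ or $b^3/(d_1d_2)$ are $O(K^C\omega/R)$, because $\rho/\eta^2=K^{24}\omega$. What is left is $(-\Delta-k^2)\Psi_0$ plus $\Psi_0$ times
\[
\frac{b^2}\rho-\frac{b^2}{d_1}=\lambda F\bigl(1+O(\kappa+\omega)\bigr)=\lambda F+O\bigl((K^{-3}+K^{21}\omega)/R\bigr).
\]
This proves \eqref{estage}.
\end{proof}

Next we assemble the pieces. Introduce the norms
\[
\|F\|_*=\sum_{j\in\mathbb Z}2^{j/2}\|F\|_{L^2(2^j\le r<2^{j+1})},\qquad\|u\|^*=\sup_RR^{-1/2}\|u\|_{L^2(r<R)},
\]
so that $|\langle u,F\rangle|\le C\|u\|^*\|F\|_*$.

\begin{lemma}\label{mirror}
Let $\delta,\epsilon\in(0,1)$, and let $\mathcal G\subset I\times(\R/2\pi\mathbb Z)$ have complement of measure less than $\delta$. There are arbitrarily large radii $R_-<R_+$ and potentials
\[
V_1\in C_0^\infty(\{2R_-<r<R_+/2\}),\qquad V_2\in C_0^\infty(\{R_+<r<2R_+\})
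\]
with the following properties. Their norms in $\cV(\gamma,\beta)$, and the sum $\sum_j\sup_{2^j\le r<2^{j+1}}|r\partial_rV_1|$, are arbitrarily small. For all $k\in I$ outside a set of measure $C_I\delta$ there is $\alpha$ with $(k,\alpha)\in\mathcal G$ such that, for every real $A$ with $\|A\|_{C^2}\le1$, some real compactly supported function $v$ on $\{r\ge R_-\}$ satisfies
\begin{gather*}
v=A(\theta)\cos(kr+\alpha)\quad(R_-\le r\le2R_-),\\
\|v\|^2\le C_IR_+/\delta,\qquad\|(-\Delta+V_1+V_2-k^2)v\|_*\le\epsilon.
\end{gather*}
\end{lemma}

\begin{proof}
Put $\tau=(2/R_0-1/r)/P^2$ and $Z=z/P$. In these variables the beam $a_0$ and the number $R_0P^2$ do not depend on $R_0$. Take $W$ and $\psi$ from Lemma \ref{capture} with target $a_0$. Use the potential $W/(rP)^2$, and choose $R_-=cR_0$ so that it is supported in $4R_-<r<R_0/2$. This potential and its $r\partial_r$ derivative are $O(1/R_0)$, and its tangential gradient is $O(R_0^{-3/2})$. The function $\cA\psi e^{ikr}$ solves the equation on $[4R_-,R_0]$ up to a negligible error.

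On $[2R_-,4R_-]$ we pass from $Ae^{ikr}$ to $\cA e^{ikr}$ by a partition of unity in $r$. On $[R_0/2,R_0]$ we pass in the same way from $\psi$ to a unimodular multiple of $a_0$. These two steps cost $O(\epsilon'+K_0^{-14})+o(1)$ in $\|\cdot\|_*$, as $R_0\to\infty$.

Then apply Lemma \ref{stage} for $0\le j<j_*=\lceil C_*\log R_0\rceil$. Since $1-2s<t$, the errors \eqref{estage} sum to at most $C/K_0+C(K_0)/N_0+o(1)$. The potentials used so far form $V_1$. The required bounds on $V_1$ follow from \eqref{Vstage} and the first two inequalities in \eqref{e2}.

Put $R_+=4R_{j_*}^{1/h}$. For each window $J$ of generation $j_*$, take $V_J$ and $Y$ from Lemma \ref{reflector} with $R=R_+$. Let $V_2=V_J(r-b)$ on the box $Q_J$, cut off as in Lemma \ref{stage}; the shift $b\in[0,2\pi/\min I]$ will be chosen in a moment. If $C_*$ is large, then $1/|J|$ and $D_{j_*}$ equal $R_+^{ht}$ and $R_+^{-hs}$ up to arbitrarily small powers of $R_+$. Up to such powers,
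\[
|V_2|\lesssim R_+^{-(1+ht)/2},\qquad r^{-1}|\nabla_\theta V_2|\lesssim R_+^{-(3+ht)/2+hs}.
\]
By the last two inequalities in \eqref{e2}, the norm of $V_2$ tends to zero.

For $r\ge R_{j_*}$ let $v=\cA a_{j_*}Y(r-b)$, cut off on $[2R_+,4R_+]$. The error here is $O(\delta^{-1/2}K_{j_*}^{-14}+1/R_+)=o(1)$. For $r\le R_{j_*}$ let $v$ be the real part of the wave constructed above, multiplied by the unimodular constant that makes the two definitions match. The resulting phase at $R_-$ has the form $\alpha=\alpha_0(k)-kb$. Averaging in $b$, we find a shift for which $(k,\alpha)\in\mathcal G$ outside a set of $k$ of measure $C_I\delta$. It remains to choose $\epsilon'$, $K_0$, $N_0$, $R_0$ in this order.
\end{proof}

It remains to derive the spectral consequence. Fix real $V_0,f\in C_0^\infty(\R^d)$ and $\delta>0$. Let $H=-\Delta+V_0+V_1+V_2$ and
\[
u=(H-k^2-i\nu)^{-1}f,\qquad p=\Im\langle u,f\rangle=\nu\|u\|^2,\qquad\nu=\epsilon/R_+.
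\]
We claim that, for a suitable $\mathcal G$ and small $\epsilon$,
\begin{equation}\label{claim}
\int_I\min(p,1)\,dk\le C_I\delta.
\end{equation}
Below, $C'$ denotes constants that depend only on $V_0,f,I,\delta$.

We use the standard scattering theory for $-\Delta+V_0$ \cite{melrose}. For every smooth $A_-$ on $\Sigma$, the equation $(-\Delta+V_0-k^2)v_0=f$ has a solution with
\[
v_0=A_-e^{-ikr}+\bigl(A_f(k)+\mathcal S(k)A_-\bigr)e^{ikr}+O(1/r),
\]
and this formula can be differentiated in $r$. Here $A_f$ is smooth, and $\mathcal S(k)$ is unitary and norm continuous in $k$. It differs by an operator with smooth kernel from a constant multiple of the antipodal map, so its spectrum is countable.

Thus $e^{2i\alpha}-\mathcal S(k)$ is invertible on an open set of $(k,\alpha)$ of full measure. Let $\mathcal G$ be a compact subset of it with complement of measure less than $\delta$. On $\mathcal G$, take $A_-=(e^{2i\alpha}-\mathcal S)^{-1}A_f$ and pass to the real part. We get a real solution
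\[
v_0=A\cos(kr+\alpha)+O(1/r),\qquad\|A\|_{C^2}\le C',
\]
with a uniform remainder. Glue it on $[R_-,2R_-]$ to the function from Lemma \ref{mirror}. Outside a set of $k$ of measure $C_I\delta$, we obtain a real compactly supported $v$ with
\[
(H-k^2)v=f+\mathcal E,\qquad\|\mathcal E\|_*\le C'\epsilon,\qquad\|v\|^2\le C'R_+.
\]
Pair this equation with $u$. Since $\langle f,v\rangle$ is real,
\begin{equation}\label{pair}
p\le\nu\|u\|\|v\|+C\|u\|^*\|\mathcal E\|_*\le C'(\epsilon p)^{1/2}+C'\epsilon\|u\|^*.
\end{equation}

We need a bound on $\|u\|^*$. Let $\mathsf E$ be the spectral resolution of $H$. On a bounded interval $\mathcal J$, the $L^2$-valued measure $V_0\mathsf E(\cdot)f$ has variation at most $\|V_0\mathsf E(\mathcal J)\|_{HS}\|f\|$. This is bounded uniformly in $V_1,V_2$, for instance by the Feynman--Kac formula. The weak type $(1,1)$ inequality for Cauchy integrals of Hilbert space valued measures then gives $\|V_0u\|\le C'$ outside a set of $k$ of measure $\delta$.

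We also use a theorem of Perthame and Vega \cite{pv}: if $d\ge3$ and both $\|V_1\|_\infty$ and $\sum_j\sup_{2^j\le r<2^{j+1}}|r\partial_rV_1|$ are small enough depending on $I$, then
\[
\|(-\Delta+V_1-k^2-i\nu)^{-1}F\|^*\le C_I\|F\|_*,\qquad k\in I,\quad0<\nu<1.
\]
Let $\zeta$ be a cutoff equal to $1$ for $r\le R_+/2$ and to $0$ for $r\ge R_+$. Then
\[
(-\Delta+V_1-k^2-i\nu)\zeta u=f-V_0u+[H,\zeta]u.
\]
Since $\|u\|_{H^1}\le C(\|u\|+\|f\|)$, we get
\[
\|u\|^*\le C'(1+R_+^{-1/2}\|u\|)=C'\bigl(1+(p/\epsilon)^{1/2}\bigr).
\]
Now \eqref{pair} gives $p\le C'\epsilon$ outside a set of measure $C_I\delta$, and \eqref{claim} follows.

Take a countable set of real $f\in C_0^\infty$ whose span is dense in $L^2$, and a sequence of intervals $I$ exhausting $(0,\infty)$. List the pairs $(f,I)$ so that each occurs infinitely often. At the $l$-th step apply \eqref{claim} with $C_I\delta<1/l$ and $\nu_l<1/l$, taking for $V_0$ the potential built so far.

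For fixed $\nu$, the left side of \eqref{claim} is continuous in $V\in L^\infty$. So if the later additions are small and far enough, their sum $V$ is smooth, belongs to $\cV(\gamma,\beta)$, and satisfies the $l$-th inequality with $2/l$ on the right for every $l$. As $\nu\to0$, $p/\pi$ converges a.e. to the density of the spectral measure of $f$. By Fatou's lemma, this density vanishes a.e. on $\R^+$ for every $f$ in our set. The negative spectrum is discrete, so $H$ has no a.c. spectrum.
\end{proof}

The two proofs meet for a reason that can be read off from \eqref{e2}. At radius $R'$ the potential can resolve momenta only to within $1/T(R')$, and can separate beams only by the angle $\eta(R')$. Reflectors of height $R^{-\gamma}$ at radius $R$ need the resolution $R^{1-2\gamma}$ and the angular width $R^{\beta-\gamma-1}$. For $\beta\le4/3$ only the first requirement matters, and $R'=R$ gives the line $\gamma+\beta=2$. For $\beta>4/3$ the second one forces $R'\ll R$, and this bends the curve.

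Several questions remain open. We have not proved sharpness for $d=2$, or for $d=3$ and $1<\beta<5/4$. Our construction needs one angular variable for the gratings and enough room in the others for the beams. We do not know what happens on the critical curve itself, or whether the range of $\Omega$ in Theorem \ref{wkb} is the whole a.c. subspace.

{\bf Remark.} In the range of Theorem \ref{main}(b) with $\beta<3/2$, condition \eqref{claim} is open in $V$ and holds on a dense set. So the potentials with no a.c. spectrum contain a dense $G_\delta$ subset of the closure of $C_0^\infty$ in $\cV(\gamma,\beta)$.

\end{document}
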